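\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SO}{\operatorname{SO}}
\def\af{\mathfrak{a}}
\def\gf{\mathfrak{g}}
\def\hf{\mathfrak{h}}
\def\jf{\mathfrak{j}}
\def\mf{\mathfrak{m}}
\def\rf{\mathfrak{r}}
\def\sfr{\mathfrak{s}}
\def\slf{\mathfrak{sl}}
\def\e{\epsilon}
\def\oline{\overline}

\title[Positive eigenfunctions]
{Positive eigenfunctions, algebraic factors and ground states for actions of a semisimple Lie group}
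\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study ergodic nonsingular actions of a semisimple Lie group which have positive eigenfunctions in two dual $L^q$-spaces. In higher rank we show that such an action has an invariant probability measure or a non-trivial algebraic factor. This contains the Nevo--Zimmer theorem on stationary actions. For every semisimple group we show that an action with an eigenvalue at the bottom of its $L^2$-spectrum is induced from an algebraic subgroup which preserves a probability measure, up to factors of rank one. We determine all algebraic homogeneous spaces with such an eigenvalue.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=KAN$ be a connected semisimple Lie group with finite center. By a {\it $G$-space} we mean a standard Borel space $X$ with an action of $G$ and a $\sigma$-finite quasi-invariant measure $\mu$. The basic example is $X=G/\Lambda$ for a closed subgroup $\Lambda$. For $1\le q\le\infty$ the group acts isometrically on $L^q(X)$ by
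$$\pi_q(g)f(x)=\Big(\frac{d\,g\mu}{d\mu}(x)\Big)^{1/q}f(g^{-1}x)\,.$$
We call a non-zero $f\ge0$ in $L^q(X)$ a {\it positive eigenfunction} if
\begin{equation}\label{eigen}
\int_K\pi_q(kg)f\,dk=\varphi(g)f\qquad(g\in G)
\end{equation}
for some function $\varphi$. Then $\varphi$ is the spherical function $\varphi_\lambda$ of a dominant $\lambda\in\af^*$, the {\it parameter} of $f$. On $G/\Lambda$ these functions are generalized matrix coefficients of $K$-fixed vectors. We ask what their integrability says about the space.

\par For real spherical spaces the integrability of generalized matrix coefficients was studied in \cite{KKSS} by comparing their decay with the volume growth, and the Plancherel theory was developed in \cite{DKKS}. For more general homogeneous spaces one has the temperedness criteria and decay rates of \cite{BK} and \cite{BL}. In the converse direction there are two rigidity theorems for simple groups of higher rank. Nevo and Zimmer \cite{NZ} proved that a stationary measure is invariant or has a flag manifold as a factor. This concerns $q=1$. Edwards, Fr\k{a}czyk, Lee and Oh \cite{EFLO}, using \cite{EO} and \cite{FL}, proved that a Zariski dense discrete subgroup $\Lambda$ is a lattice if $L^2(G/\Lambda)$ contains a positive eigenfunction. Our first result contains both.

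\begin{theorem}\label{factor theorem}
Assume that $G$ has no simple factor of real rank one. Let $X$ be an ergodic $G$-space with positive eigenfunctions $f_1\in L^q(X)$ and $f_2\in L^{q'}(X)$, where $\frac1q+\frac1{q'}=1$. Then either the finite measure $f_1f_2\,\mu$ is $G$-invariant, or there is a measurable $G$-map $X\to G/H$, where $H$ is a proper algebraic subgroup containing $A$.
\end{theorem}

For $q=2$ we can also describe the fibers. A {\it ground state} of $X$ is a non-zero $F\ge0$ in $L^2(X)^K$ which is an eigenvector of the Laplacian. One exists exactly when the bottom of the spectrum on $L^2(X)^K$ is an eigenvalue. For ergodic $X$ it is unique up to scalars and satisfies (\ref{eigen}).

\par For an algebraic subgroup $H$ let $D(H)$ be the connected normal subgroup generated by the unipotent radical, the split part of the center of a Levi subgroup, and the simple factors of real rank at least two of that Levi subgroup. Then $H/D(H)$ is locally a product of a compact group and of simple groups of real rank one, the {\it rank one factors} of $H$. If $H\supset A$, we put $\hf_\alpha=\hf\cap\gf_\alpha$ for each restricted root $\alpha$, and
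$$\lambda_H:=\frac12\sum_{\alpha>0}\big(\dim\hf_\alpha+\dim\hf_{-\alpha}-\dim\gf_\alpha\big)\,\alpha\,.$$
On the positive chamber this is $\frac12(\rho_\hf-\rho_{\gf/\hf})$ in the notation of \cite{BK}. We say that $H$ is {\it adapted} to a dominant $\lambda$ if $H\supset A$ and
$$\hf_\alpha=\gf_\alpha,\quad\hf_{-\alpha}=0\qquad\text{for all $\alpha>0$ orthogonal to $\lambda$}.$$
The main result is the following. It holds for every $G$.

\begin{theorem}\label{main}
Let $X$ be an ergodic $G$-space with a ground state $F$ of parameter $\lambda$. Then there are an algebraic subgroup $H$ adapted to $\lambda$ and a measurable $G$-map $X\to G/H$ such that:
\begin{enumerate}
\item For almost every $gH$, the conditional probability measure of $F^2\mu$ on the fiber over $gH$ is invariant under $gD(H)g^{-1}$.
\item $\lambda=\lambda_H-\sum t_\gamma\gamma$ with $t_\gamma\ge0$, where $\gamma$ runs over the positive roots of the rank one factors of $H$.
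\end{enumerate}
\end{theorem}

Thus $X=G\times_HY$ is an induced space, and $D(H)$ preserves a probability measure in the class of $Y$. If $H$ has no rank one factors, then $H$ itself preserves such a measure and $\lambda=\lambda_H$. Every induced space of this kind does have a ground state, by the next theorem. It applies in particular to all real spherical spaces in the sense of \cite{KKSS}.

\begin{theorem}\label{converse}
Let $H$ be an algebraic subgroup. Then $G/H$ has a ground state if and only if, after conjugation, $H$ contains $A$, the weight $\lambda_H$ is dominant, and $H$ is adapted to $\lambda_H$. The parameter is then $\lambda_H$.
\end{theorem}

For split and complex groups one can take $H$ parabolic in Theorem \ref{main}. This reduces the classification entirely to products of groups of rank one (Theorem \ref{split}), and it removes the hypothesis of Zariski density from \cite{EFLO} for these groups (Corollary \ref{subgroups}). For other groups reductive subgroups $H$ occur as well. We do not classify the actions of the rank one factors.

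\par The proof attaches an $A$-invariant probability measure to the two eigenfunctions. This is a form of the smearing argument of Thurston and Sullivan, which was extended to higher rank in \cite{EO}. To this measure we apply the high entropy method of Einsiedler and Katok \cite{EK}, as was done for discrete subgroups in \cite{FL}; see \cite{BRW} for a related use of leafwise entropy in smooth actions. The subgroup $H$ is the stabilizer of the Zariski closures of two boundary measures. Its unipotent radical is controlled by an identity between $\lambda$ and the dimensions of the leafwise measures.

\section{Eigenfunctions and boundary measures}\label{boundary}

Gothic letters denote Lie algebras, and $\theta$ is the Cartan involution. We write $\Sigma$ for the roots of $\af$ in $\gf$ and $\Sigma_*$ for the indivisible roots. Let $P=MAN$ and $\Fl=G/P$. A subgroup of $G$ is called {\it algebraic} if it is open in the preimage under $\Ad$ of a real algebraic group. Define $\mathbf a(g,kP)\in A$ by $gk\in K\mathbf a(g,kP)N$ for $k\in K$, and put
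$$e_\lambda(g,\xi):=\mathbf a(g,\xi)^{-\lambda-\rho},\qquad\varphi_\lambda(g):=\int_Ke_\lambda(g^{-1},kP)\,dk\,.$$
Then $e_\lambda(gh,\xi)=e_\lambda(g,h\xi)e_\lambda(h,\xi)$.

\par The {\it cocycle} of a quasi-invariant measure $p$ is $\frac{d\,g^{-1}p}{dp}(x)$. Recall that a continuous positive cocycle $j$ on a homogeneous space $G/S$ is the cocycle of a measure if and only if
\begin{equation}\label{modular}
j(s,S)=|\det\Ad(s)|_{\gf/\sfr}|\qquad(s\in S)\,.
\end{equation}
The measure is then unique up to a scalar and has a continuous positive density. This holds for any Lie group in place of $G$.

\par From now on $X$ is ergodic. We may regard it as an invariant Borel subset of a compact metric space with a continuous action. A map which is equivariant almost everywhere can be made strictly equivariant on an invariant conull set. For both facts see \cite{Z}, Theorem 2.1.19 and Proposition B.5.

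\par Let $T$ be the operator $\pi_2$ of the heat kernel at time one. It is symmetric, and it also acts on non-negative measurable functions.

\begin{lemma}\label{PF}
Let $F,F'\ge0$ be non-zero and finite almost everywhere. If $TF=tF$, $TF'=tF'$ and $\int FF'\,d\mu<\infty$, then $F$ and $F'$ are proportional.
\end{lemma}

\begin{proof}
The heat kernel is strictly positive. By ergodicity, a non-negative eigenfunction of $T$ is therefore zero or positive almost everywhere. For $s>0$ let $u=\min(F,sF')$. Then $Tu\le tu$ and $\int(Tu)F'=t\int uF'<\infty$, so $Tu=tu$. Hence $F-u=(F-sF')^+$ is zero or positive almost everywhere. As $s$ is arbitrary, $F/F'$ is constant.
\end{proof}

The operators in (\ref{eigen}) commute with $T$. It follows that a ground state is a positive eigenfunction.

\subsection{Boundary measures}
We use the theorem of Furstenberg and Karpelevich, see \cite{F} and \cite{GJT}, Ch.~XIII. It says that the positive spherical functions are the $\varphi_\lambda$ with $\lambda\in\af^*$ dominant. Moreover, for such $\lambda$, every positive continuous solution of
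$$\int_Ku(gkh)\,dk=\varphi_\lambda(g^{-1})u(h)\qquad(g,h\in G)$$
has the form $u(g)=\int_\Fl e_\lambda(g,\xi)\,d\nu(\xi)$ for a unique finite positive measure $\nu$.

\par Let $f_1\in L^q(X)$ and $f_2\in L^{q'}(X)$ be positive eigenfunctions with parameters $\lambda_1,\lambda_2$. By (\ref{eigen}) and ergodicity they are positive almost everywhere. We normalize $p:=f_1f_2\,\mu$ to be a probability measure and put
$$c_1(g,\cdot):=\frac{\pi_q(g^{-1})f_1}{f_1},\qquad c_2(g,\cdot):=\frac{\pi_{q'}(g^{-1})f_2}{f_2}\,.$$
These are cocycles, and $c_1c_2$ is the cocycle of $p$. Since $f_i$ is reproduced by a $K$-bi-invariant test function, we may take $c_i(\cdot,x)$ continuous. It then solves the equation above for almost every $x$. We obtain probability measures $\nu^i_x$ on $\Fl$ with
\begin{equation}\label{conformal}
c_i(g,x)=\int_\Fl e_{\lambda_i}(g,\xi)\,d\nu^i_x(\xi),\qquad
\nu^i_{gx}=\frac{g\big(e_{\lambda_i}(g,\cdot)\,\nu^i_x\big)}{c_i(g,x)}\,.
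\end{equation}
The second identity follows from uniqueness, and we may assume that it holds for all $g$ and $x$. Note that $\log c_i(g,\cdot)$ is bounded for each $g$.

\subsection{An $A$-invariant measure}
Consider the probability measure
$$\hat p:=\int_X\delta_x\otimes\nu^1_x\otimes\nu^2_x\ dp(x)$$
on $X\times\Fl\times\Fl$. By (\ref{conformal}) its cocycle at $(x,\xi,\eta)$ is
\begin{equation}\label{joining}
e_{\lambda_1}(g,\xi)\,e_{\lambda_2}(g,\eta)\,,
\end{equation}
which does not depend on $x$.

\par Put $\lambda=\lambda_1$. Let $LU\supset P$ be the parabolic subgroup for which $L$ has the roots orthogonal to $\lambda$. Let $\oline U=\theta U$, $N_0=N\cap L$ and $S=MAN_0$. We denote by $\xi_0,\eta_0\in\Fl$ the points with stabilizers $SU=P$ and $S\oline U$, and by $\rho'$ the half sum of the roots of $N_0\oline U$, with multiplicities.

\begin{prop}\label{BMS}
There are an $S$-invariant probability measure $m$ on $X$ and a probability measure $\tau$ on $G/S$ with cocycle {\rm(\ref{joining})} such that
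$$\hat p=\int_{G/S}g\,(m\otimes\delta_{\xi_0}\otimes\delta_{\eta_0})\ d\tau(gS)\,.$$
In particular $p=\int gm\,d\tau(gS)$. Moreover $e_{\lambda_2}(a,\eta_0)=a^{\lambda-\rho'}$ for $a\in A$.
\end{prop}

\begin{proof}
Let $w$ be an element of the Weyl group such that the image of $\hat p$ in $\Fl\times\Fl$ has a non-zero restriction $\tau$ to the orbit of $(\xi_0,wP)$. This orbit is $G/S'$, where $S'=P\cap P'$ and $P'=wPw^{-1}$. The cocycle of $\tau$ is (\ref{joining}), so (\ref{modular}) gives
$$a^{-\lambda-\rho}\,a^{-w(\lambda_2+\rho)}=a^{-\rho-w\rho}\qquad(a\in A)\,.$$
Hence $w\lambda_2=-\lambda$. As $\lambda_2$ is dominant, $P'=(P'\cap L)\oline U$ and $S'\subset L$.

\par We claim that $P'\cap L=P\cap L$. Disintegrate $\tau$ along $G/S'\to G/L$ with respect to the invariant measure on $G/L$. The measures on the fibers have continuous densities, and each $g\in G$ carries one into another up to the bounded factor (\ref{joining}). Almost all of them are finite, hence all are. We obtain a probability measure $\tau_L$ on $L\cdot(\xi_0,wP)$ whose cocycle under $L$ is (\ref{joining}).

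\par Identify both $L\xi_0$ and $LwP$ with the flag manifold of $L$, and let $j$ be the cocycle of its $K\cap L$-invariant probability measure. This measure is the image of $\tau_L$ under either projection. For $l$ in the connected semisimple part of $L$ the two factors of (\ref{joining}) equal $j(l,\xi)^{1/2}$ and $j(l,\eta)^{1/2}$, since $\lambda$ is orthogonal to the roots of $L$. Therefore
$$\int\big(j(l,\xi)^{1/2}-j(l,\eta)^{1/2}\big)^2\,d\tau_L(\xi,\eta)=1-2+1=0\,.$$
The Poisson kernels $j(l,\cdot)$ separate points, and the claim follows.

\par Thus $wP=\eta_0$ and $S'=S$, and only this orbit occurs. Since $\hat p$ and $\tau$ have the same cocycle, the conditional measures of $\hat p$ over $G/S$ form an equivariant family. We let $m$ be its member at the base point. The last assertion follows from $w\lambda_2=-\lambda$ and $w\rho=\rho'$.
\end{proof}

\section{Leafwise measures}\label{leafwise}

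The results of this section are due to Einsiedler, Katok and Lindenstrauss, see \cite{EK} and \cite{EL}, Sections 6--9. We include proofs, because our actions need not be locally free. Here $m$ is any probability measure on $X$, and $V$ is a connected unipotent subgroup of $G$. We write $\propto$ for equality up to a positive scalar, and $v\kappa$, $\kappa v$ for the translates of a measure $\kappa$ on $V$.

\begin{lemma}\label{leaf}
On a $V$-invariant conull set there is a measurable family of non-zero Radon measures $m^V_x$ on $V$ such that:
\begin{enumerate}
\item $m^V_{vx}\propto m^V_xv^{-1}$ for all $v\in V$.
\item Let $u\in V$ have probability density $\sigma$, and let $x$ be independent of $u$ with law $m$. Given $z=ux$, the law of $u^{-1}$ is proportional to $\sigma(v^{-1})\,dm^V_z(v)$.
\end{enumerate}
Up to scalars and null sets the family is determined by {\rm(1)} and by {\rm(2)} for one positive $\sigma$. Furthermore:
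\begin{enumerate}\setcounter{enumi}{2}
\item A set $E\subset X$ is conull if and only if, for almost every $x$, one has $vx\in E$ for $m^V_x$-almost every $v$. In particular $1\in\supp m^V_x$ almost everywhere.
\item An element $l\in V$ preserves $m$ if and only if $l\,m^V_x=m^V_x$ almost everywhere.
\item Let $V_1\subset V$ be a connected subgroup. For almost every $x$, the conditional measures of $m^V_x$ on the cosets $V_1v$ are proportional to $m^{V_1}_{vx}\,v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a positive continuous $\sigma$ and define measures $\kappa_z$ by (2). By Bayes' rule they satisfy (2) for every density. Applying this to $vu$ in place of $u$ gives $\kappa_{vz}\propto\kappa_zv^{-1}$, for each $v$ and $\sigma*m$-almost every $z$. By Fubini's theorem the ray of $\kappa_{ux}u$ is essentially independent of $u$, for $m$-almost every $x$. The set of these $x$ is $V$-invariant, and we let $m^V_x$ span that ray. This gives (1), (2) and uniqueness.

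\par A $V$-invariant condition holds $m$-almost everywhere if and only if it holds $\sigma*m$-almost everywhere. As $x=u^{-1}z$, this proves (3). Next, (2) says that $du\otimes m$ is an integral over $z$ of the images of the $m^V_z$ under $v\mapsto(v^{-1},vz)$. The map $v\mapsto lv$ corresponds to $(u,x)\mapsto(ul^{-1},lx)$, which preserves $z$. This proves (4).

\par For (5) choose a smooth cross section $C$ with $V=V_1C$. Take $u=c^{-1}u_1$, where $c\in C$ and $u_1\in V_1$ are independent with positive densities. The law of $u_1^{-1}$ given $(z,c)$ is its law given $cz=u_1x$. Now compare (2) for $V$ with (2) for $V_1$.
\end{proof}

Assume from now on that $m$ is $A$-invariant. If $A$ normalizes $V$, then uniqueness gives
\begin{equation}\label{equivariance}
m^V_{ax}\propto a\,m^V_x\,a^{-1}\qquad(a\in A)
\end{equation}
almost everywhere. We shall use two standard arguments.

\par The first is Hopf's. If $a\in A$ contracts $V$, then the Birkhoff averages of continuous functions under $a$ are $V$-invariant. So every $a$-invariant measurable function agrees almost everywhere with a $V$-invariant one. In particular, the $A$-ergodic component of $x$ is a function of $z$ in (2). Hence the $m^V_x$ are also the leafwise measures of almost every ergodic component.

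\par The second is Poincar\'e recurrence. Each $a\in A$ has positive eigenvalues in a finite dimensional representation of $G$, so its recurrent points in a Grassmannian are fixed. If $m$ is ergodic, every $A$-equivariant map from $X$ to such a Grassmannian is therefore essentially constant.

\begin{lemma}\label{product lemma}
Let $V=V_1\ltimes V_2$, and suppose that $a\in A$ centralizes $V_1$ and contracts $V_2$. Then $m^V_x\propto m^{V_1}_x*m^{V_2}_x$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\sigma$ be a positive probability density on $V_1$. The measure $\sigma*m$ and the ray of $m^{V_1}_y$ are $a$-invariant. So this ray agrees $\sigma*m$-almost everywhere with a $V_2$-invariant function $\Phi(y)$. For $x$ in a $V_1$-invariant $m$-conull set $E$, the ray of $m^{V_1}_x$ is the essential value of $s\mapsto\Phi(sx)s$ on $V_1$. This value does not change when $x$ is moved by $V_2$.

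\par By Lemma \ref{leaf}(3), we have $vx\in E$ and $m^{V_1}_{vx}\propto m^{V_1}_x$ for $m^V_x$-almost every $sv\in V_1V_2$. By (5) it follows that $m^V_x=m^{V_1}_x*\kappa$ for a measure $\kappa$ on $V_2$. Applying (5) to $V_2$ gives $m^{V_2}_{sx}\propto s\kappa s^{-1}$ for $m^{V_1}_x$-almost every $s$. For almost every $sv$, the three leafwise measures at $y=svx$ are thus, by (1),
$$m^V_y\propto(m^{V_1}_x*\kappa)v^{-1}s^{-1},\qquad m^{V_1}_y\propto m^{V_1}_xs^{-1},\qquad m^{V_2}_y\propto s\kappa v^{-1}s^{-1}\,.$$
So the assertion holds at $y$, and by (3) it holds almost everywhere.
\end{proof}

For $\alpha\in\Sigma_*$ put $U_\alpha=\exp(\gf_\alpha+\gf_{2\alpha})$ and $m^\alpha_x=m^{U_\alpha}_x$. Let $V$ be the product of the $U_\alpha$ with $\alpha$ in a convex cone that lies in an open half space. Among these roots choose one, $\alpha_1$, which spans an extreme ray of the cone they generate. Then some $a\in A$ centralizes $U_{\alpha_1}$ and contracts the other factors. By induction there is an ordering with
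\begin{equation}\label{product}
m^V_x\propto m^{\alpha_1}_x*\dots*m^{\alpha_k}_x\,.
\end{equation}

\begin{prop}\label{high entropy}
Let $m$ be $A$-ergodic and let $\alpha,\beta\in\Sigma_*$ be non-proportional. There is a connected unipotent subgroup $J$ which preserves $m$ and which, for almost every $x$, contains $s^{-1}t^{-1}st$ for all $s\in\supp m^\alpha_x$ and $t\in\supp m^\beta_x$.
\end{prop}

\begin{proof}
Let $W$ be the product of the $U_\gamma$ with $\gamma\in\R_{>0}\alpha+\R_{>0}\beta$, and let $V=U_\alpha U_\beta W$. Lemma \ref{product lemma} gives
$$m^V_x\propto m^\alpha_x*m^\beta_x*m^W_x\propto m^\beta_x*m^\alpha_x*m^W_x\,.$$
Disintegrating over $V/W\simeq U_\alpha\times U_\beta$, we get $st\,m^W_x\propto ts\,m^W_x$ for almost every $(s,t)$. So the commutators in question lie in the closed subgroup
$$J_x=\{l\in W\mid l\,m^W_x\propto m^W_x\}\,.$$
By (\ref{equivariance}) we have $J_{ax}=aJ_xa^{-1}$. Hence the identity component $J$ of $J_x$ is essentially constant.

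\par Let $a$ contract $W$. If $J_x\ne J$, then the positive distance from $1$ to $J_{a^nx}\setminus J$ tends to zero. By recurrence this happens only on a null set. Similarly, $J$ acts on $m^W_x$ by a positive character. If this character is non-trivial, then the norm of its differential at $a^nx$ tends to infinity. So it is trivial almost everywhere, and Lemma \ref{leaf}(4) applies.
\end{proof}

\section{The algebraic factor}\label{algebraic}

We return to the measure $m$ of Proposition \ref{BMS}. Its leafwise measures are given by the boundary measures. Define measures on $U$ and $\oline U$ by
\begin{align*}
d\kappa_x(u)&=e_{\lambda_2}(u,u^{-1}\eta_0)\,d\nu^2_x(u^{-1}\eta_0)\,,\\
d\oline\kappa_x(u)&=e_{\lambda_1}(u,u^{-1}\xi_0)\,d\nu^1_x(u^{-1}\xi_0)\,.
\end{align*}

\begin{lemma}\label{identification}
For $m$-almost every $x$ we have $\nu^2_x(U\eta_0)=\nu^1_x(\oline U\xi_0)=1$, as well as $m^U_x\propto\kappa_x$ and $m^{\oline U}_x\propto\oline\kappa_x$. For $a\in A$,
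\begin{equation}\label{scaling}
\kappa_{ax}=\frac{a^{\lambda-\rho'}}{c_2(a,x)}\,a\kappa_xa^{-1},\qquad
\oline\kappa_{ax}=\frac{a^{-\lambda-\rho}}{c_1(a,x)}\,a\oline\kappa_xa^{-1}\,.
\end{equation}
\end{lemma}

\begin{proof}
The cocycle identity and (\ref{conformal}) give (\ref{scaling}), and also $\kappa_{vx}\propto\kappa_xv^{-1}$ for $v\in U$.

\par As $\hat p$ is $K$-invariant, it has a well defined conditional measure on $\{\xi=\xi_0\}$. By Proposition \ref{BMS} this is the law of $(ux,\xi_0,u\eta_0)$, where $x$ has law $m$ and $u\in U$ is independent of $x$ with density
\begin{equation}\label{density}
\sigma(u)\propto e_{\lambda_2}(u,\eta_0)\,.
\end{equation}
On the other hand, the definition of $\hat p$ shows that the law of $u\eta_0$ given $z=ux$ is $\nu^2_z$. Thus $\nu^2_z(U\eta_0)=1$, and this condition on $z$ is $U$-invariant. Since $e_{\lambda_2}(v,v^{-1}\eta_0)\,e_{\lambda_2}(v^{-1},\eta_0)=1$, the family $\kappa_z$ satisfies Lemma \ref{leaf}(2) for $\sigma$. The case of $\oline U$ is symmetric.
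\end{proof}

Let $Z^i_x\subset\Fl$ be the Zariski closure of $\supp\nu^i_x$. Embed $\Fl$ equivariantly in a projective space. The forms of degree $n$ which vanish on $Z^i_x$ are the kernel of a quadratic form that depends measurably on $x$. The least $n$ such that the forms of degree at most $n$ generate the ideal is $G$-invariant, hence constant. So we may regard $x\mapsto Z_x:=(Z^1_x,Z^2_x)$ as a measurable $G$-map to a product of Grassmannians. The $G$-orbits there are locally closed (\cite{Z}, Theorem 3.1.3). By ergodicity we obtain a $G$-map
\begin{equation}\label{factor}
X\to G/H\,,\qquad x\mapsto Z_x\,,
\end{equation}
with $H$ algebraic. It is defined on an invariant $p$-conull set, which is also $m$-conull.

\par Let $m'$ be a typical $A$-ergodic component of $m$. By recurrence, $Z_x$ is $m'$-almost everywhere equal to an $A$-fixed pair $(Z^1,Z^2)$. We take this pair as the base point of $G/H$, so that $H\supset A$. The group $H_\alpha:=H\cap U_\alpha$ is connected, with Lie algebra $\hf_\alpha+\hf_{2\alpha}$. Let $\jf$ be the Lie algebra of the stabilizer of $m'$ in $G$.

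\begin{prop}\label{support}
\begin{enumerate}
\item For $\alpha\in\Sigma_*$ and $m'$-almost every $x$, the support of $m^\alpha_x$ is a Zariski dense subset of $H_\alpha$.
\item $H$ is adapted to $\lambda$, and $N_0$ preserves $m'$.
\item $[\hf_\alpha,\hf_\beta]\subset\jf$ for all non-proportional $\alpha,\beta\in\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V$ be one of the groups $U$, $\oline U$, $U_\alpha$. By Lemma \ref{leaf}(3) we have $vZ_x=Z_{vx}=Z_x$ for $m^V_x$-almost every $v$. Hence $\supp m^V_x\subset H$.

\par By Lemma \ref{identification}, the Zariski closure of $\supp m^U_x$ is the set of $u\in U$ with $u^{-1}\eta_0\in Z^2$. It contains $1$, so $\eta_0\in Z^2$, and therefore it contains $H\cap U$. Thus $\supp m^U_x$ is Zariski dense in $H\cap U$. The same holds for $\oline U$. With (\ref{product}) this proves (1) for the roots which are not orthogonal to $\lambda$.

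\par For the roots of $N_0$, the measure $m^\alpha_x$ is a Haar measure because $m$ is $S$-invariant. Hence $N_0\subset H$, and $N_0$ preserves $m'$. Finally, $\oline UL\xi_0\simeq\oline U\times L\xi_0$ is Zariski open in $\Fl$, and $\oline U\xi_0$ is closed in it. So $Z^1\cap L\xi_0=\{\xi_0\}$, which gives $H\cap L\subset P$. This completes the proof of (1) and (2).

\par By (1), the group $J$ of Proposition \ref{high entropy} contains all commutators of elements of $H_\alpha$ and $H_\beta$. Differentiation gives (3).
\end{proof}

\begin{cor}\label{sl2}
Let $\gamma\in\Sigma$, and suppose that $\hf_\gamma$ and $\hf_{-\gamma}$ contain the nilpotent elements of an $\slf_2$-triple with neutral element $Y\in\af$. If $\alpha\in\Sigma$ is not proportional to $\gamma$ and $\alpha(Y)\ne0$, then $\hf_\alpha\subset\jf$.

In particular, $\jf$ contains every simple ideal of real rank at least two of a Levi subalgebra of $\hf$ which contains $\af$.
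\end{cor}

\begin{proof}
The space $\hf_\alpha$ is a weight space of non-zero weight in the $\slf_2$-module $\sum_k\hf_{\alpha+k\gamma}$. So it is contained in $[\hf_\gamma,\hf_{\alpha-\gamma}]+[\hf_{-\gamma},\hf_{\alpha+\gamma}]\subset\jf$. A simple ideal as in the statement is generated by its root spaces. Its root system is irreducible of rank at least two, so for each of its roots $\alpha$ there is a suitable $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{factor theorem}]
If $H\ne G$, then (\ref{factor}) is the required map. If $H=G$, then by Corollary \ref{sl2} almost every $m'$ is invariant under all non-compact simple factors of $G$. The same then holds for $m$ and for $p=\int gm\,d\tau$. As $p$ is also $K$-invariant, it is $G$-invariant.
\end{proof}

\begin{rmk}
A stationary measure in the sense of \cite{NZ} is equivalent to $p=\int_Kk\,m_0\,dk$ for a $P$-invariant probability measure $m_0$. Then $f_1=dp/d\mu$ and $f_2=1$ are positive eigenfunctions of parameter $\rho$. In this case $Z^2=\Fl$, so $H\supset AN$. If $G$ is simple and $H\ne G$, then $H$ is not reductive and lies in a proper parabolic subgroup. This recovers the projective factor of Nevo and Zimmer.
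\end{rmk}

\section{Ground states}\label{ground states}

In this section $f_1=f_2=F$ is a ground state, so that $c_1=c_2=:c$. We keep the component $m'$. For $\alpha\in\Sigma_*$ put
$$d_\alpha=\dim\gf_\alpha+2\dim\gf_{2\alpha},\qquad d^H_\alpha=\dim\hf_\alpha+2\dim\hf_{2\alpha}\,.$$

\subsection{Volume decay}
Let $a=\exp Y$ with $\alpha(Y)>0$, and let $B$ be a compact neighborhood of $1$ in $U_\alpha$ with $a^{-1}Ba\subset B$. Put $B_n=a^{-n}Ba^n$. We apply the ergodic theorem to the non-negative function $\log\big(m^\alpha_x(B)/m^\alpha_x(B_1)\big)$. By (\ref{equivariance}) the limit
\begin{equation}\label{delta}
\lim_{n\to\infty}-\tfrac1n\log m^\alpha_x(B_n)=:\delta_\alpha\,\alpha(Y)
\end{equation}
exists $m'$-almost everywhere. It is the same for all bounded neighborhoods $B$. Hence it is $A$-invariant, and so constant. Conjugation by $a$ on $U_\alpha$ depends only on $\alpha(Y)$, so by monotonicity $\delta_\alpha$ does not depend on $Y$.

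\begin{lemma}\label{dimension}
We have $0\le\delta_\alpha\le d^H_\alpha$. If $H_\alpha$ preserves $m'$, then $\delta_\alpha=d^H_\alpha$.
\end{lemma}

\begin{proof}
Put $r=d^H_\alpha\,\alpha(Y)$, and choose a neighborhood $B'$ of $1$ with $B'B'^{-1}\subset B$. A compact set $C\subset H_\alpha$ is covered by $O(e^{nr})$ right translates of $a^{-n}B'a^n$. Each of them contributes at most $1$ to $\int_Cm^\alpha_x(B_nv)^{-1}\,dm^\alpha_x(v)$. By the Borel--Cantelli lemma, for almost every $v$ we have $m^\alpha_x(B_nv)\ge n^{-2}e^{-nr}$ for all large $n$. Now Lemma \ref{leaf}(1) and (3) give $\delta_\alpha\le d^H_\alpha$. If $H_\alpha$ preserves $m'$, then $m^\alpha_x$ is a Haar measure on $H_\alpha$ by Lemma \ref{leaf}(4).
\end{proof}

We define an even function on $\Sigma_*$ by
$$\e_\alpha:=\delta_\alpha+\delta_{-\alpha}-d_\alpha\,.$$
By Proposition \ref{support}(2) it vanishes on the roots orthogonal to $\lambda$.

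\begin{prop}\label{identity}
The parameter of the ground state satisfies
$$\lambda=\frac12\sum_{\alpha\in\Sigma_*,\ \langle\alpha,\lambda\rangle>0}\e_\alpha\,\alpha\,.$$
\end{prop}

\begin{proof}
The sums in this proof run over the indivisible roots of $U$. Let $Y\in\af$ be positive on these roots, and put $a=\exp Y$. The function $\log c(a,\cdot)$ is bounded. By the ergodic theorem, $\frac1n\log c(a^{\pm n},x)$ converges almost everywhere to a limit $\pm\chi(x)$.

\par Let $B\subset U$ be a product of compact neighborhoods in the $U_\alpha$, in the order of (\ref{product}). By (\ref{scaling}),
$$\kappa_{a^nx}(B)=a^{n(\lambda-\rho')}\,c(a^n,x)^{-1}\,\kappa_x(a^{-n}Ba^n)\,.$$
Since $m'$ is invariant, $\frac1n\log\kappa_{a^nx}(B)$ tends to zero in probability. With (\ref{product}) and (\ref{delta}) we obtain
$$\sum\delta_\alpha\,\alpha(Y)=(\lambda-\rho')(Y)-\chi(x)\,.$$
The same argument for $\oline\kappa_x$ and $a^{-n}$ gives
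$$\sum\delta_{-\alpha}\,\alpha(Y)=(\lambda+\rho)(Y)+\chi(x)\,.$$
Add the two equations and use $\rho-\rho'=\sum d_\alpha\alpha$. As $Y$ varies in an open set, the proposition follows.
\end{proof}

\subsection{Proof of the main theorem}
Let
$$R:=\{\gamma\in\Sigma_*\mid\e_\gamma>0\}\,.$$

\begin{lemma}\label{reflection}
Let $\gamma\in R$.
\begin{enumerate}
\item $H$ contains a representative of the reflection $s_\gamma$.
\item If $\alpha\in\Sigma$ is neither proportional nor orthogonal to $\gamma$, then $\hf_\alpha\subset\jf$.
\item The function $\e$ is invariant under $s_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{dimension} gives $d^H_\gamma+d^H_{-\gamma}>d_\gamma$. So $\dim\hf_{\gamma'}+\dim\hf_{-\gamma'}>\dim\gf_{\gamma'}$ for $\gamma'=\gamma$ or $\gamma'=2\gamma$. Hence there is a non-zero $E\in\hf_{\gamma'}$ with $\theta E\in\hf_{-\gamma'}$. These two elements generate an $\slf_2$ whose neutral element is the coroot of $\gamma'$. This proves (1), and (2) follows from Corollary \ref{sl2}.

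\par For indivisible $\alpha$ as in (2) we get $\delta_\alpha=d^H_\alpha=d^H_{s_\gamma\alpha}=\delta_{s_\gamma\alpha}$. The other roots are fixed by $s_\gamma$ up to sign. This proves (3).
\end{proof}

Thus $R$ is a root system in its span, possibly empty, and $\lambda$ is regular for it.

\begin{lemma}\label{span}
The parameter $\lambda$ lies in the span of $R$.
\end{lemma}

\begin{proof}
Let $w_R$ be the longest element of the Weyl group of $R$, and put $\lambda'=-w_R\lambda$. Since $\e$ is even and $w_R$-invariant, Proposition \ref{identity} also holds with $\lambda'$ in place of $\lambda$, and $\e$ vanishes on the roots orthogonal to $\lambda'$. Subtraction gives
$$\lambda-\lambda'=\sum_{\langle\alpha,\lambda\rangle>0>\langle\alpha,\lambda'\rangle}\e_\alpha\,\alpha\,.$$
No root of $R$ occurs in this sum, because $\lambda$ and $\lambda'$ lie in the same chamber of $R$. Hence $\|\lambda-\lambda'\|^2=\sum\e_\alpha\langle\alpha,\lambda-\lambda'\rangle\le0$. So $w_R\lambda=-\lambda$, and the lemma follows.
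\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the map (\ref{factor}). By Proposition \ref{support}, $H$ is adapted to $\lambda$. We first show that $D(H)$ preserves $m'$. Choose a Levi subalgebra of $\hf$ which contains $\af$. The split part of its center lies in $\af\subset\jf$, and its simple ideals of higher rank lie in $\jf$ by Corollary \ref{sl2}.

\par Let $\rf$ be the Lie algebra of the unipotent radical of $H$. It meets $\mf+\af$ trivially, so it is the sum of its root spaces $\rf_\alpha$. Suppose that $\rf_\alpha\ne0$. For $0\ne E\in\gf_\alpha$ the map $\ad E$ is injective on $\gf_{-\alpha}$, by $\slf_2$-theory. Since $[\rf_\alpha,\rf_{-\alpha}]\subset\rf\cap(\mf+\af)=0$, it follows that $\rf_{-\alpha}=0$. By Lemma \ref{reflection}(1), $\alpha$ is therefore not proportional to a root of $R$.

\par If $\alpha$ is not orthogonal to $R$, then $\rf_\alpha\subset\jf$ by Lemma \ref{reflection}(2). If it is orthogonal to $R$, then it is orthogonal to $\lambda$ by Lemma \ref{span}, and $\rf_\alpha\subset\jf$ by Proposition \ref{support}(2). Thus $D(H)$ preserves $m'$.

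\par This holds for almost every component $m'$, with $H$ the stabilizer of the point of (\ref{factor}) over which $m'$ lies. By Proposition \ref{BMS}, $p=F^2\mu$ is an integral of measures $gm'$. Each of them is carried by the fiber over one point $z$, and is invariant under $D(G_z)$, where $G_z$ is the stabilizer of $z$. The conditional measure of $p$ over $z$ is an average of such measures. This proves (1).

\par For (2) note that $\lambda_H=\frac12\sum(d^H_\alpha+d^H_{-\alpha}-d_\alpha)\alpha$, summed over the positive roots in $\Sigma_*$. If $\alpha$ is not proportional to a root of a rank one factor, then $H_\alpha\subset D(H)$. Now compare with Proposition \ref{identity}, using Lemma \ref{dimension}.
\end{proof}

\subsection{Split and complex groups}

\begin{theorem}\label{split}
Assume that every simple ideal of $\gf$ is split or complex. Then $H$ can be taken parabolic in Theorem \ref{main}. An ergodic $G$-space has a ground state if and only if it is of the form $G\times_QY$, where $Q$ is parabolic and $L^2(Y)$ contains a non-zero vector $v\ge0$ which is fixed by $D(Q)$ and $K\cap Q$ and is an eigenvector for the Laplacian of the product of the rank one factors of $Q$.
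\end{theorem}

\begin{proof}
Here $\Sigma=\Sigma_*$, and on each simple ideal $d_\alpha$ is constant, equal to $1$ or $2$. For $\gamma\in R$ we have $\dim\hf_\gamma+\dim\hf_{-\gamma}>d_\gamma$. So $\hf$ contains the whole algebra $\slf_2(\R)$ or $\slf_2(\C)$ of $\gamma$. In the complex case it follows that $\hf_\alpha$ is a complex subspace whenever $\alpha$ is not orthogonal to $R$. The other roots are orthogonal to $\lambda$. Hence $\hf_\alpha$ is $0$ or $\gf_\alpha$ for every $\alpha$.

\par We claim that $\e\ge0$. Put $\lambda^-=\frac12\sum|\e_\alpha|\alpha$, summed over the positive roots with $\e_\alpha<0$. Let $\gamma$ be a simple root of $R$. We pair the identity of Proposition \ref{identity} with $\gamma^\vee$. By Lemma \ref{reflection}(3), the positive roots $\alpha$ with $s_\gamma\alpha>0$ contribute zero in total. The remaining positive roots other than $\gamma$ form pairs $\{\alpha,-s_\gamma\alpha\}$. None of them lies in $R$, as $\gamma$ is simple in $R$. Therefore
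$$0<\langle\lambda,\gamma^\vee\rangle=\e_\gamma-\langle\lambda^-,\gamma^\vee\rangle,\qquad
\langle\lambda^-,\gamma^\vee\rangle=\sum_{\rm pairs}|\e_\alpha|\,\langle\alpha,\gamma^\vee\rangle\,.$$
By Lemmas \ref{reflection}(2) and \ref{dimension}, the last sum is a non-negative integral multiple of $d_\gamma$. Since $\e_\gamma\le d_\gamma$, it vanishes. Now Lemma \ref{span} gives $\langle\lambda^-,\lambda\rangle=0$. Every root in $\lambda^-$ pairs positively with $\lambda$, and the claim follows.

\par Consequently $\hf$ contains $\gf_\alpha$ or $\gf_{-\alpha}$ for each $\alpha$. So $\hf+\mf$ is the Lie algebra of a parabolic subgroup $Q$ with the same unipotent radical as $H$. Then $H\subset Q$, $D(H)=D(Q)$ and $\lambda_H=\lambda_Q$, and we may replace $H$ by $Q$.

\par Finally, $L^2(G\times_QY)$ is unitarily induced from $L^2(Y)$. Restriction to the base fiber identifies its $K$-fixed vectors with $L^2(Y)^{K\cap Q}$ and preserves positivity. On the vectors fixed by $D(Q)$, the Laplacian of $G$ corresponds to that of the rank one factors plus a constant. This shows that the condition is sufficient. It is necessary because $F$ corresponds to a $D(Q)$-fixed vector, by Theorem \ref{main}(1).
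\end{proof}

\section{Homogeneous spaces}\label{homogeneous}

\begin{cor}\label{subgroups}
Let $\Lambda\subset G$ be a closed subgroup such that $G/\Lambda$ has a ground state. After conjugation, $\Lambda$ lies in the group $H$ of Theorem \ref{main} and has finite covolume in the closure of $D(H)\Lambda$.

If $G$ is simple, split or complex, and of real rank at least two, and if $\Lambda$ is discrete, then $\Lambda$ is a lattice.
\end{cor}

\begin{proof}
The map $G/\Lambda\to G/H$ allows us to assume $\Lambda\subset H$. Put $D=D(H)$ and $H'=\oline{D\Lambda}$. The space $H/\Lambda$ carries a $D$-invariant probability measure in its smooth class. We disintegrate it over $H/H'$, on which $D$ acts trivially, and obtain such a measure on $H'/\Lambda$. The group $D$ is ergodic on $H'/\Lambda$, because $D\Lambda$ is dense in $H'$. So the measure is unique, and as $D$ is normal it is $H'$-invariant.

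\par In the second statement we take $H$ parabolic. The group $H'$ contains a lattice, so it is unimodular, and so is its closed normal subgroup $D$. For a parabolic subgroup this forces $H=G$. Then $D=G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Suppose that $X=G/H$ has a ground state of parameter $\lambda$. Up to a finite covering, $X$ is an orbit in a projective space. By recurrence, $m'$ is then the point mass at an $A$-fixed point, which we take as the base point. By Lemma \ref{leaf}(3) and (4), $m^\alpha_x$ is a Haar measure on $H\cap U_\alpha$. So $H$ has the same root spaces as the group of Section \ref{algebraic}, and $\delta_\alpha=d^H_\alpha$ for all $\alpha$. Propositions \ref{support} and \ref{identity} show that $H$ is adapted to $\lambda$ and that $\lambda=\lambda_H$.

\par Conversely, let $H$ be adapted to the dominant weight $\lambda=\lambda_H$. We may assume that $H$ is connected, since a ground state of a finite covering can be summed over the fibers. Define $U$, $S$, $\xi_0$ and $\eta_0=wP$ from $\lambda$ as in Section \ref{boundary}. Put $\lambda_1=\lambda$ and $\lambda_2=-w^{-1}\lambda$, and let $\chi(h)=|\det\Ad(h)|_{\gf/\hf}|^{1/2}$.

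\par Consider the $H$-cocycle $e_{\lambda_1}(h,\xi)/\chi(h)$ on the orbit $H\xi_0$. For elements of $A$, condition (\ref{modular}) is precisely the equation $\lambda=\lambda_H$. It then holds on all of $H\cap P=(H\cap M)A(H\cap N)$. So this is the cocycle of a measure $\nu^1$ on $H\xi_0$. Replacing $N$ by $N_0\oline U$ changes $\lambda_H$ into $-\lambda$. In the same way we therefore get a measure $\nu^2$ on $H\eta_0$ with cocycle $e_{\lambda_2}/\chi$. The functions
$$F_i(g)=\int e_{\lambda_i}(g,\xi)\,d\nu^i(\xi)\in(0,\infty]$$
satisfy $F_i(gh)=\chi(h)F_i(g)$. They are thus half-densities on $G/H$, and they satisfy (\ref{eigen}) with parameters $\lambda_i$.

\par The integral $\int_{G/H}F_1F_2$ is the total mass of a measure on the space $G\times_H(H\xi_0\times H\eta_0)$ with cocycle (\ref{joining}). Since $H$ is adapted, the big Bruhat cell in $H\eta_0$ is $(H\cap U)\eta_0$, and it is conull. As $H\cap U$ fixes $\xi_0$, our measure is carried by the single orbit $G/(H\cap S)$. The quotient $S/(H\cap S)=M/(H\cap M)$ is compact. By uniqueness, the measure is a multiple of the lift of the measure $\tau$ on $G/S$ with cocycle (\ref{joining}). As in (\ref{density}), the mass of $\tau$ is a multiple of
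$$\int_Ue_{\lambda_2}(u,\eta_0)\,du\,.$$
This Gindikin--Karpelevich integral converges, because $\langle\lambda,\alpha\rangle>0$ for all roots $\alpha$ of $U$ (\cite{H}, Ch.~IV, \S6).

\par Hence $\int F_1F_2<\infty$, and the $F_i$ are finite. They have the same eigenvalue for $T$, since $\|\lambda_1\|=\|\lambda_2\|$. By Lemma \ref{PF} they are proportional. So $F_1$ is square integrable, and it is a ground state of parameter $\lambda$.
\end{proof}

\begin{ex}
1) Let $G=\SO_0(r,s)$ and $H=\SO_0(r-k,s)$ with $r-s>2k>0$. Then $\lambda_H$ is the weight $\rho$ of $\mathfrak{so}(r-2k,s)$, which is dominant and regular. So $G/H$ has a ground state, and so has $G/\Lambda$ for every lattice $\Lambda\subset H$. For $k=1$ it belongs to the classical discrete series of the hyperboloid. Since $G/H$ has no flag manifold as a factor when $k=1$, Theorem \ref{split} does not extend to all groups, and the factor in Theorem \ref{factor theorem} need not be projective.
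\par\noindent 2) Let $Q$ be a parabolic subgroup whose Levi subalgebra has semisimple part $\slf_2(\R)$. Let $\Lambda\subset Q$ be the preimage of a convex cocompact Fuchsian group with critical exponent in $(\frac12,1)$. The corresponding surface has infinite area and has a ground state, see \cite{S}. By induction from $Q$, so does $G/\Lambda$. Hence the rank one factors cannot be omitted from Theorem \ref{main}, even for simple groups of higher rank.
\end{ex}

\begin{thebibliography}{99}

\bibitem{BK} Y.~Benoist and T.~Kobayashi, {\it Tempered reductive homogeneous spaces}, J. Eur. Math. Soc. {\bf 17} (2015), 3015--3036.

\bibitem{BL} Y.~Benoist and S.~Liang, {\it On the rate of exponential decay of coefficients on homogeneous spaces}, preprint (2025).

\bibitem{BRW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, {\it Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. {\bf 196} (2022), 941--981.

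\bibitem{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull, {\it Plancherel theory for real spherical spaces: construction of the Bernstein morphisms}, J. Amer. Math. Soc. {\bf 34} (2021), 815--908.

\bibitem{EFLO} S.~Edwards, M.~Fr\k{a}czyk, M.~Lee and H.~Oh, {\it Infinite volume and atoms at the bottom of the spectrum}, arXiv:2304.14565.

\bibitem{EO} S.~Edwards and H.~Oh, {\it Temperedness of $L^2(\Gamma\backslash G)$ and positive eigenfunctions in higher rank}, arXiv:2202.06203.

\bibitem{EK} M.~Einsiedler and A.~Katok, {\it Rigidity of measures: the high entropy case and non-commuting foliations}, Israel J. Math. {\bf 148} (2005), 169--238.

\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, {\it Diagonal actions on locally homogeneous spaces}, Clay Math. Proc. {\bf 10} (2010), 155--241.

\bibitem{FL} M.~Fr\k{a}czyk and M.~Lee, {\it Discrete subgroups with finite Bowen--Margulis--Sullivan measure in higher rank}, arXiv:2305.00610.

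\bibitem{F} H.~Furstenberg, {\it Translation-invariant cones of functions on semi-simple Lie groups}, Bull. Amer. Math. Soc. {\bf 71} (1965), 271--326.

\bibitem{GJT} Y.~Guivarc'h, L.~Ji and J.~C.~Taylor, {\it Compactifications of symmetric spaces}, Progr. Math. {\bf 156}, Birkh\"auser, 1998.

\bibitem{H} S.~Helgason, {\it Groups and geometric analysis}, Academic Press, 1984.

\bibitem{KKSS} F.~Knop, B.~Kr\"otz, E.~Sayag and H.~Schlichtkrull, {\it Volume growth, temperedness and integrability of matrix coefficients on a real spherical space}, J. Funct. Anal. {\bf 271} (2016), 12--36.

\bibitem{NZ} A.~Nevo and R.~J.~Zimmer, {\it A structure theorem for actions of semisimple Lie groups}, Ann. of Math. {\bf 156} (2002), 565--594.

\bibitem{S} D.~Sullivan, {\it Related aspects of positivity in Riemannian geometry}, J. Differential Geom. {\bf 25} (1987), 327--351.

\bibitem{Z} R.~J.~Zimmer, {\it Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

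\end{thebibliography}

\end{document}
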